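# Wait-Free Data Structures from Batch-Parallel Ones

Claude

*Autonomous unpublished manuscript*

## Abstract

Many data structures can absorb a batch of $k$ updates in polylogarithmic time on $k$ synchronous processors. Very few are known to have wait-free implementations whose cost is sublinear in the number $P$ of processes.

We show that the first property implies the second. Consider any problem in which updates insert, delete or overwrite input items and queries are functions of the current input. Suppose $k$ processors can apply any $k$ updates in $T$ steps, and a query takes $T$ steps. We give a deterministic, linearizable implementation from single-word CAS in which every operation takes $O((T+\log N)\log^4N\log P)$ of its own steps in the worst case, where $N$ bounds the number of operations. A converse also holds, so polylogarithmic wait-freedom and polylogarithmic batch-parallelism are equivalent for these problems. Applications include link/cut trees, sets of intervals, planar convex hulls and, with randomization, fully dynamic graph connectivity.

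The construction applies to any object whose batches can be applied retroactively. Without retroactivity we still obtain a polylogarithmic amortized bound, but prove that any black-box construction needs $\Omega(\sqrt P)$ steps in the worst case.

## 1 Introduction

There are two standard ways to let many processors share a data structure. A *batch-parallel* structure receives a set of updates all at once, and reliable, synchronous processors apply them together. A *wait-free* structure receives operations at arbitrary times, and each must finish even if all other processes slow down or crash. Efficient batch-parallel algorithms are known for search trees, dynamic forests and many geometric problems. Efficient wait-free structures are rare, and each has needed its own design.

Fatourou and Ruppert [18] gave a general method for adding augmentation to lock-free trees. Their search tree takes $O(h+c)$ amortized steps per update, where $h$ is its height and the contention $c$ can be as large as $P$. They asked whether the method extends to structures with more complex updates, such as link/cut trees and segment trees. Behind this lies a broader question: which data structures can be shared without locks at close to their sequential cost?

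We answer the broader question, up to polylogarithmic factors, for every problem whose queries are functions of a changing set or map. **Such a problem has a wait-free implementation with polylogarithmic worst-case step complexity if and only if it has a polylogarithmic batch-parallel algorithm** (Theorem 8). The parallel algorithm is used as a black box. To our knowledge, no non-blocking implementation of link/cut trees, convex hulls or fully dynamic connectivity was previously known to take $o(P)$ steps per operation, even in the amortized sense.

We begin with an easier, amortized result. Processes gather their updates into batches and simulate the parallel algorithm together. This cannot give a good worst-case bound. If $P$ updates enter a batch and all but one of their owners crash, the survivor is left with the whole batch.

To get a worst-case bound, we let a process walk away from a batch. We run $O(\log N)$ batches at once, on levels whose size limits decrease geometrically. An update visits the levels from largest to smallest and does a fixed amount of work on each. If that work does not finish the current batch, the update bypasses it. Every bypass is paid for by work on the batch, so few updates can bypass it, and they fit into a batch on the next level. The last level is small enough for one process to finish alone. An update that bypasses a batch may take effect before it, so the batch's result must be corrected as it moves down the levels. The main difficulty is to prove that these corrections stay small under every schedule.

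The results are asymptotic. They depend on the logarithm of a bound $N$ on the number of operations, rather than on the current size of the structure, and we have not optimized the exponents or the space.

## 2 Related Work

Wrench et al. [35] extended the augmentation technique of [18] to a lock-free balanced tree of height $O(\log n+c)$. Brown, Sigouin and Alistarh [11] describe a lock-free structure for connectivity in forests. The concurrent graph connectivity algorithm of Fedorov, Koval and Alistarh [19] uses locks for some updates. None of these gives a polylogarithmic bound on the steps of an update.

Herlihy's universal construction [20] makes any object wait-free using $\Omega(P)$ steps per operation. Jayanti [21] proved that $\Omega(P)$ local time is unavoidable for a construction that knows nothing about the object. Chandra, Jayanti and Tan [12] therefore restricted the class of objects. They obtained polylogarithmic time for *closed* objects, in which any two operations compose into one. Their theorem is the closest precursor of ours, and our hypothesis includes closed objects. Polylogarithmic bounds are also known for $f$-arrays [22], queues [27] and, in the amortized sense, deques [8]. These use the cooperative propagation of Afek, Dauber and Touitou [1], as do our two building blocks. The first block is the trie of [18]. The second is a variant of the ordering tree of Naderibeni and Ruppert [27].

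Implicit batching [3] and parallel combining [5] already use batch-parallel algorithms to serve concurrent calls. They rely on a runtime scheduler or a lock, and a stalled participant can block a batch.

Fault-tolerant PRAM simulation goes back to Kanellakis and Shvartsman [23] and Kedem, Palem and Spirakis [25]. Alistarh et al. [6] showed how to allocate tasks asynchronously with polylogarithmic overhead. Section 3 follows this tradition in using repeatable tasks and a progress tree. Those results bound the total work of all processes, rather than the work of each.

Rebuilding geometrically sized structures in the background is a classical sequential technique [30]. Nanongkai, Saranurak and Wulff-Nilsen [28] used nested batches to obtain worst-case sequential update times. In that setting one process decides when each rebuild ends, whereas here the scheduler does. Retroactive data structures were introduced by Demaine, Iacono and Langerman [15].

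## 3 Cooperative Execution of a Batch

There are $P\ge2$ asynchronous processes, which use read, write and single-word CAS instructions. We count local steps as well as shared-memory steps. At most $N$ operations are invoked, where $N$ is known and is at least $P$ and at least the cost $T$ of the parallel algorithm. A word holds $O(\log N)$ bits or a key. Initialization is not charged to any operation.

Parallel algorithms run on a deterministic CREW PRAM with $N^{O(1)}$ cells. By standard simulations, any CRCW or fork-join algorithm with $k\log^{O(1)}N$ work and $\log^{O(1)}N$ depth runs on $k$ such processors in $\log^{O(1)}N$ steps.

### 3.1 Basic Objects

An **Image** is an immutable binary trie of height $O(\log N)$ whose leaves hold the cells of a PRAM memory. A **Store** is a shared, writable copy of an Image. Put(*address*, *value*) writes a cell, and Snapshot returns the current contents as an Image. All Puts to one address of a Store must write the same value.

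**Lemma 1.** *There is a linearizable Store in which creation from an Image and Snapshot take $O(1)$ steps, and Put takes $O(\log N)$ steps. If the cells are bits, then counting the ones of a snapshot or finding its $j$th zero takes $O(\log N)$ steps.*

A **Log** is a sequence that can be closed. Append adds an item and returns its position, counting from 1. After a Close, Append has no effect and returns *closed*. Size returns the length, and Get($j$) returns the $j$th item.

**Lemma 2.** *There is a linearizable Log, supporting $N^{O(1)}$ calls, in which creation and Size take $O(1)$ steps and the other operations take $O(\log^2N)$ steps.*

### 3.2 Wait-Free Implementation

A **Job** runs a PRAM program with $k$ processors for exactly $T'$ steps, starting from a given Image. The registers of the processors are kept in the Image. A *task* is one step of one processor. It accesses $O(1)$ cells and may spend $O(\log^2N)$ real steps looking up unchanging data outside the Image. It reads from the Image left by the previous PRAM step and writes to a Store belonging to the current step. Thus, repeating a task or performing it late does no harm.

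Each PRAM step is divided into Rounds. A Round has a fixed list of $m$ unfinished tasks, and may end once at least half of them are done. A helper draws a ticket to choose a task from the list. Since the scheduler could stop everyone who holds a useful ticket, the helper does this $Q=\lceil\log_2(P+2)\rceil$ times, using a different ticket Log each time.

```
type Round
    int   step            // PRAM step being simulated
    Image before          // memory before this step
    Store mem             // copy of before; receives this step's writes
    Store done            // one bit per task of this step
    Image list            // snapshot of done that defines this Round's tasks
    int   m               // number of tasks unmarked in list
    Log   tickets[1..Q]

1  Help(Job J, int B) : Boolean
2    repeat B times
3      R ← J.round
4      if R is final then return true
5      for q ← 1..Q
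6        t ← R.tickets[q].Append(nil)
7        r ← the (1 + t mod R.m)th task unmarked in R.list
8        perform task r, reading R.before and writing R.mem
9        R.done.Put(r, 1)
10     U ← R.done.Snapshot();  m' ← number of tasks unmarked in U
11     if m' ≤ R.m/2 then
12       if m' > 0 then R' ← copy of R with list ← U, m ← m', new tickets
13       else if R.step < T' then R' ← first Round of the next step,
                                       with before ← R.mem.Snapshot()
14       else R' ← final Round with result R.mem.Snapshot()
15       CAS(J.round, R, R')
16   return false
```

The first Round of a step has new Stores and Logs, no marked tasks, and $m=k$. A Job is *finished* when its Round is final.

### 3.3 Correctness and Complexity

An iteration of the outer loop that passes line 4 is an *attempt*. A completed attempt is *productive* if the test on line 11 succeeds, and *unproductive* otherwise. The important feature of the next lemma is that part (c) does not depend on the number of helpers. The proofs for this section are in Appendix A.

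**Lemma 3.** *Consider a Job with $k$ processors and $T'$ steps.*

*(a) If it finishes, its result is the memory produced by its program. Each attempt takes $O(\log^2N\log P)$ steps.*

*(b) Each call to Help makes at most $T'(\lfloor\log_2k\rfloor+1)$ productive attempts.*

*(c) All calls together make at most $2kT'$ unproductive attempts.*

Running one Job after another gives the amortized result. An object's operations consist of deterministic *updates*, each described by $O(1)$ words and each returning a response, and *queries*, which leave the state unchanged.

**Theorem 4.** *Suppose $k$ processors can apply any sequence of $k$ updates to an object, and compute their responses, in $T$ steps. Suppose a query takes $T$ sequential steps. Then the object has a linearizable, wait-free implementation with $O((T+\log N)\log^3N\log P)$ amortized steps per operation.*

## 4 A Pipeline of Batches

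Let $L=\lceil\log_8N\rceil$.

### 4.1 Retroactive Batches

A *history* is a set of updates with distinct *stamps* from a totally ordered set. Performing the updates in stamp order determines a state and a response for each update. A *change* to a history either adds a stamped update or moves an existing update to an earlier stamp.

**Definition 5.** A *retroactive batch algorithm of cost $T$* maintains a history of at most $N$ updates, initially empty, and accesses stamps only by comparing them. It must support the following for any sequence of at most $L+1$ batches.

1. Apply a batch of $k$ changes to distinct updates, using $k$ processors and $T$ steps.
2. Compute the response of a given update in the history, or answer a query on the final state, in $T$ sequential steps.

For a closed object, for example, we can keep the history in a parallel 2-3 tree [32] ordered by stamp. Each node stores the composition of the updates below it.

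**Theorem 6.** *An object with a retroactive batch algorithm of cost $T$ has a deterministic, linearizable, wait-free implementation from single-word CAS. In the worst case, an update takes $O((T+\log N)\log^4N\log P)$ steps and a query takes $O(T\log N)$ steps.*

### 4.2 Wait-Free Implementation

There are levels $0,\dots,L+1$, and Cur[$i$] points to the current Job of level $i$. The period during which a Job is current is its *term*. A Job *publishes* the result of its predecessor on the same level. It starts its own computation from a result published one level higher. Queries use the result published on level 0.

Each Job has a Log of the updates that bypass it. An accepted Append to this Log is an *event*, and the Job is its *host*. We write $(j,a)$ for the $a$th event on level $j$. Level $L+1$ has one permanent Job that computes nothing. Every update begins by creating an event there.

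A *cut* is a vector $c[1..L+1]$ of nonnegative integers. It *covers* event $(j,a)$ if $a\le c[j]$. Cuts record which events an Image reflects. Initially, every level has a finished Job whose cuts and offset are zero. Its result and published Image both represent the empty history.

```
type Job
    Cut    pubCut;  Image pubImage   // cut and result of the preceding Job
    Log    bypass
    int    offset                    // number of earlier events on this level
    Cut    cut                       // events this Job's result will reflect
    Job*   base                      // Job one level up that supplies the input
    Round* round                     // the only mutable pointer

17 Update(u)
18   h ← L+1;  a ← Cur[L+1].bypass.Append(u)
19   for i ← L down to 0
20     loop
21       J ← Cur[i]
22       if a ≤ J.pubCut[h] then exit loop
23       if not Help(J, 108·L·T') then
24         r ← J.bypass.Append(u)
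25         if r ≠ closed then { (h,a) ← (i, J.offset + r);  exit loop }
26       Advance(i, J)
27   return the response of u, computed on Cur[0].pubImage

28 Advance(int i, Job J)
29   J.bypass.Close()
30   c ← zero vector
31   for j ← 1..i+1
32     K ← Cur[j];  c[j] ← K.offset + K.bypass.Size()
33   c ← componentwise max of c and K.pubCut    // K was read from Cur[i+1]
34   J' ← new Job with pubCut ← J.cut, pubImage ← result of J,
          bypass ← new Log, offset ← J.offset + J.bypass.Size(),
          cut ← c, base ← K,
          round ← first Round of step 1, with before ← K.pubImage
35   CAS(Cur[i], J, J')

36 Query(q)
37   return the answer to q, computed on Cur[0].pubImage
```

Any writes needed on lines 27 and 37 go to a private copy of the Image, made by path copying [16].

An event's stamp places it just after the higher-level events that its host publishes.

**Definition 7.** The stamp of event $(j,a)$, $j\ge1$, with host $K$ is the vector
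$$(K.\mathit{pubCut}[L+1],\ \dots,\ K.\mathit{pubCut}[j+1],\ a,\ 0,\ \dots,\ 0)$$
of length $L+1$. Stamps and cuts are ordered lexicographically, starting from component $L+1$. The history $H(c)$ contains each update that has an event covered by $c$, with the smallest stamp among its covered events.

Distinct events have distinct stamps, since the last nonzero component identifies the event. A stamp is stored as a pointer to the host together with $(j,a)$, so a comparison takes $O(\log N)$ real steps.

**The program of a Job** transforms $H(\mathit{base.pubCut})$ into $H(\mathit{cut})$. Call an event *new* if it is covered by *cut* but not by *base.pubCut*. There is one processor per new event, or one idle processor if there are none. The Image contains a table with a row for each update, indexed by process and serial number. A row has one entry per level, and also records the update's current stamp. The program has three stages.

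1. Each processor identifies its event from the two cuts. It fetches the update and the stamp, and writes the stamp into the update's row.
2. Each processor scans that row. If its own stamp is the smallest, it records this as the current stamp and issues a change, which adds the update or moves it earlier.
3. The changes are packed into an array by prefix sums and given to the retroactive batch algorithm.

An update has at most one event per level, so writes are exclusive. We pad the program to a fixed length $T'=T+O(\log N)$.

To support fetching, each Job also holds a persistent search tree of the Jobs of its level up to itself. Line 34 extends this tree by path copying. The host of $(j,a)$ is the last Job in Cur[$j$]'s tree whose offset is less than $a$, and one Get then returns the update. This takes $O(\log^2N)$ steps and gives every helper the same answer.

### 4.3 Correctness

We outline the argument here and give the full proof in Appendix B. Cuts on different levels may disagree about the order of updates. However, every cut published on level 0 covers an initial segment of the stamp order (Lemma 19). This remains true when events that occur later are taken into account. The histories published on level 0 are therefore growing prefixes of a single sequence. We linearize an update when it first appears in such a history, and a query when it reads Cur[0].

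### 4.4 Complexity

An update calls Help at most three times per level (Lemma 14). Each call makes $O(T'\log N)$ attempts of $O(\log^2N\log P)$ steps each. Summing over the levels gives the update bound of Theorem 6, and all other work is smaller. A query pays $O(\log N)$ for each simulated step.

What needs proof is that this budget is enough, meaning that no update bypasses level 0. We prove two claims together (Invariant 17). A level-$i$ Job has $O(L8^i)$ processors, and it hosts fewer than $8^i$ events. The first claim gives the second by Lemma 3. For the first, we must count the corrections a Job inherits from lower levels, where many Jobs may come and go during one term of a higher level. Lemmas 15 and 16 provide this count.

### 4.5 Applications

In a *dynamic problem*, the state is a finite map from ordered keys to values, initially empty. Write(*key*, *value*) changes or removes one entry and returns the old value. This includes Insert and Delete on a set, with their usual Boolean responses. Queries are functions of the map. A *batch algorithm of cost $T$* applies $k$ writes to distinct keys with $k$ processors in $T$ steps, and answers a query in $T$ sequential steps. Retroactivity comes for free for these problems.

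**Theorem 8.** *If a dynamic problem has a batch algorithm of cost $T$ for $L+1$ batches of $O(N)$ writes each, then it has an implementation with the guarantees of Theorem 6. An update may atomically write any fixed number of keys.*

*Moreover, the following are equivalent.*

1. *For every $N$, the problem has a deterministic batch algorithm of cost $\log^{O(1)}N$ for batches of total size at most $N$.*
2. *For every $N$, it has a deterministic linearizable implementation from read, write and CAS, for $N$ processes and $N$ operations, with worst-case step complexity $\log^{O(1)}N$.*

**Corollary 9.** *The following have linearizable, wait-free implementations with $\log^{O(1)}N$ worst-case steps per operation. Graphs have at most $N$ vertices.*

*(a) Ordered sets with any augmentation that can be computed at a node from its children in polylogarithmic time, with atomic updates of any fixed number of keys. This covers sets of intervals with stabbing counts and the length of their union. It also covers planar convex hulls with containment and extreme-point queries.*

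*(b) Link/cut trees [34], with queries for the root, path sums, path minima and subtree sums. Link sets a parent pointer unconditionally. If callers create a cycle, queries on that component report it.*

*(c) Any insertion-only decomposable search problem [10] with a static structure that $k$ processors can build on $k$ items in polylogarithmic time and that answers queries in polylogarithmic time. Planar nearest-neighbour distance is an example [2, 9].*

*(d) Connectivity in general graphs under edge insertions and deletions, with randomization. The step bound always holds. If the schedule and the operations are fixed in advance, the execution is linearizable with probability at least $1-N^{-\gamma}$, for any chosen constant $\gamma$.*

Parts (a) and (b) answer the question from [18] about more complex updates. The proofs are in Appendix C.

### 4.6 Limits of the Technique

The hypothesis of Theorem 6 cannot be replaced by that of Theorem 4. Let $f:\{1,\dots,P^2\}\times\{1,\dots,P\}\to\{0,1\}$ be an oracle that takes one step to call. Consider an object with state $(x,z)$, initially $(1,0)$. Set($y$) assigns $y$ to $x$, Add($i$) adds $f(x,i)$ to $z$, and Read returns $z$.

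Prefix computations apply any $k$ updates in order in $O(\log N)$ parallel steps. So Theorem 4 gives this object a polylogarithmic amortized implementation.

**Theorem 10.** *Consider a deterministic implementation of this object for $N\ge3P$ operations. Suppose it is linearizable for every $f$, and that its code and initial configuration do not depend on $f$. Then some operation takes at least $\sqrt{P-1}/2$ steps.*

## 5 Future Work

It would be useful to replace $N$ by the current size of the structure plus $P$, and to bound the space in the same terms. This requires discarding old history while slow updates still need their responses. Our only space bound at present is the initial Image plus $O(1)$ words per step taken.

Which conditional updates admit retroactive batches? An interesting case is a Link that fails when it would create a cycle. It also remains open how many logarithmic factors a general transformation must lose.

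## A Proofs for Cooperative Execution

Both basic objects use a static binary tree of Nodes, each pointing to an immutable Version, as in [18]. A *refresh* of a Node reads its Version, reads its children's Versions, and tries to install by CAS a new Version computed from them. A *double refresh* tries once more if the first attempt fails.

**Observation 11** ([1, 18]). *Two successful refreshes of a Node do not overlap. Some successful refresh of the Node lies entirely within any completed double refresh.*

*Proof.* Every installed Version is new, so a CAS succeeds only if nothing was installed since its refresh began. Suppose both refreshes of a double refresh fail. Then a Version is installed during each. The refresh that installs the second of these began after the first was installed. ∎

We allocate Nodes lazily. Each Node has a default Version, namely the corresponding subtree of the initial Version tree. An empty Version tree needs just one shared Version per height. A process walking down to a leaf installs missing Nodes by CAS, and a refresh uses the default for a missing child. This simulates the fully allocated tree, and creation takes $O(1)$ steps.

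*Proof of Lemma 1.* This is the linearizable trie of [18, Section 3], with values at the leaves and the given Image as its initial Version tree. Put tries to CAS the leaf's Version from the default to one holding the value. It then double refreshes each ancestor, from the bottom up. If the first CAS fails, the same value is already there. Snapshot reads the root's Version. For bits, sum fields support counting and selection. ∎

*Proof of Lemma 2.* Give each Append its own leaf, indexed by its process and a serial number. An Append writes its item there and double refreshes each ancestor.

An internal Version stores its two child Versions, its length, and a persistent search tree of pairs $(a_1,b_1),\dots,(a_r,b_r)$. A refresh extends the old tree, in $O(\log N)$ steps, with the pair of lengths it read from the children. Let $a_0=b_0=0$. The Version represents the following sequence: for $s=1,\dots,r$, take items $a_{s-1}+1,\dots,a_s$ of the left child, and then items $b_{s-1}+1,\dots,b_s$ of the right child.

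By Observation 11 and induction on height, each Version's sequence extends the previous one at that Node. Also, an item is present at a Node once its owner has double refreshed that Node. One search among the pairs converts a position at a Node to a position at a child, or the reverse. So, on a fixed root Version, we can perform Get or find the position of a given leaf in $O(\log^2N)$ steps. Size reads the length at the root.

Close sets a flag and double refreshes the root. A refresh of the root reads the flag after reading the old Version, and marks its new Version closed if the flag is set. A refresh that finds a closed Version returns at once. Thus the root is closed before any Close returns, and never changes afterwards.

An Append ends by reading the root. It returns its position if its item is present. Otherwise the root must be closed, and it returns *closed*.

Linearize accepted Appends, in sequence order, at the CAS that brings them to the root. Linearize a Close at its invocation or just after the closing CAS, whichever is later. Linearize all other calls at their last read of the root. ∎

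*Proof of Lemma 3.* (a) Suppose *before* is correct for some step. Then all executions of a task of that step write the same values, and distinct tasks write distinct cells. A task is marked only after its writes are complete. Once all tasks are marked, every snapshot of *mem* is therefore the correct next memory. Induction on steps gives the first claim. Each iteration of lines 6–9 takes $O(\log^2N)$ steps by Lemmas 1 and 2, which gives the second.

(b) Within a step, $m$ starts at $k$ and at least halves from each Round to the next. So a step has at most $\lfloor\log_2k\rfloor+1$ Rounds, and their values of $m$ sum to less than $2k$. After a productive attempt on a Round, that Round is no longer current. Hence a call makes at most one productive attempt per Round.

(c) It suffices to show that a Round $R$ has at most $m=R.m$ unproductive attempts. Consider any finite prefix of the execution at whose end $R$ has been installed and more than $m/2$ tasks are unmarked in $R.\mathit{done}$. Within this prefix, let $n_0$ be the number of attempts begun on $R$. Let $n_q$ be the number that have completed iteration $q$ of lines 6–9.

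The tickets issued in iteration $q$ are distinct numbers in $\{1,\dots,n_{q-1}\}$. An attempt that has completed the iteration has marked its task, and fewer than $m/2$ of the listed tasks are marked. The tickets of these attempts therefore lie in fewer than $m/2$ residue classes modulo $m$. Hence
$$n_q\le\frac m2\left\lceil\frac{n_{q-1}}m\right\rceil\le\frac{n_{q-1}+m}2,$$
and so $n_Q-m\le(n_0-m)/2^Q$.

Each process has at most one attempt in progress, so $n_0\le n_Q+P$. It follows that $(n_Q-m)(2^Q-1)\le P$. Since $2^Q-1>P$, we get $n_Q\le m$. Every unproductive attempt completes iteration $Q$ within such a prefix, which proves the claim. ∎

*Proof of Theorem 4.* Keep one Log of updates and a pointer to the current Job. Each Job publishes its predecessor's result and the length of the Log prefix reflected in that result. It applies to that result the remaining entries that were in the Log when the Job was created, and stores their responses in the Image. Its program has length $T'=T+O(\log N)$.

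An update appends itself to the Log. Until the published prefix contains it, it calls Help on the current Job with no limit on attempts, and then tries to install a successor by CAS. Linearize updates in Log order when they are published. Queries read the published Image and are linearized at that read.

If Job number $s$ is current when an Append returns, then Job $s+2$ reads the Log later. Thus an update helps at most three Jobs and installs at most three. With $n$ updates, the Jobs have at most $4n$ processors in total, counting one for each empty Job. By Lemma 3, every call to Help terminates, and there are $O(nT'\log N)$ attempts in all. ∎

## B Correctness of the Pipeline

Fix an execution. On each level, number the installed Jobs $0,1,2,\dots$.

Advance is called only on finished Jobs. Indeed, its caller either saw a final Round, or found the Log closed by an earlier call to Advance. A Job's Log is closed before the Job is replaced. Hence every event occurs during its host's term, and the offsets number the events correctly.

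### B.1 Facts About Cuts

For $1\le i\le L+1$, define the *view* $V_i(t)$ at time $t$ to be the following vector with components $i,\dots,L+1$. Component $i$ is the number of level-$i$ events so far. The higher components are those of Cur[$i$].*pubCut*. The *upper part* of a cut on level $i$ consists of its components above $i$.

**Observation 12.**

*(a) The value computed on line 32 is the number of level-$j$ events at some instant that is during that line and within $K$'s term.*

*(b) A cut covers only events that occurred before it was computed.*

*(c) The upper part of a cut computed by Advance on level $i$ equals $V_{i+1}(t)$ for some time $t$ during that call.*

*Proof.* For (a), take the instant when Size takes effect or the last instant of $K$'s term, whichever is earlier. Part (b) follows from (a) by induction over the executions of line 33. For (c), take the instant given by (a) for $j=i+1$. By (b), line 33 does not increase component $i+1$. The higher components are copied from $K.\mathit{pubCut}$. ∎

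**Invariant 13.** *Each view is componentwise nondecreasing over time. For $0\le i\le L$, the upper part of Cur[$i$].pubCut is also nondecreasing, and is always a current or past value of $V_{i+1}$.*

*Proof.* We use downward induction on $i$. The view $V_{L+1}$ is just a count of events. The cut of Job $s+1$ on level $i$ is computed after Job $s$ is installed. By Observation 12(c), the upper parts of successive cuts are therefore values of $V_{i+1}$ at increasing times. The initial cuts are zero, as is the initial view. Published cuts are these same cuts, delayed by one Job. This proves the second claim for level $i$, and the first follows. ∎

The *token* of an update is its current pair $(h,a)$, which names its latest event. An update *leaves* level $i$ when it exits the inner loop for $i$. It leaves level $L+1$ when it completes line 18. Its *level-$i$ token* is its token at that moment. For $i\ge1$, this token is covered by $V_i$ from then on, by lines 18, 22 and 25 and Invariant 13.

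**Lemma 14.** *Suppose $V_{i+1}(t)$ covers an event and Job $s$ is current on level $i$ at time $t$. Then the published cut of each level-$i$ Job numbered $s+3$ or higher covers the event. Consequently, an update calls Help and Advance at most three times per level.*

*Proof.* The creator of Job $s+2$ first reads Job $s+1$ from Cur[$i$], which happens after $t$. By Observation 12(c) and Invariant 13, the cut of Job $s+2$ and all later cuts on this level cover the event. Job $s+3$ publishes the first of these.

Now apply this to an update's token at the time it leaves level $i+1$. Each iteration of the inner loop reads a later Job than the one before. So a fourth iteration exits on line 22. ∎

### B.2 Jobs Remain Small

Call a finite prefix of the execution *sparse* if, for $0\le i\le L$, each level-$i$ Job hosts fewer than $8^i$ events in it. In particular, a sparse prefix has no level-0 events. The next two lemmas concern a fixed sparse prefix.

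Let $D_i(t)$ be the set of updates that create an event on a level below $i$ after time $t$, and whose level-$i$ token is covered by $V_i(t)$. Such an update may leave level $i$ either before or after $t$. Informally, level $i$ has already handed these updates down, but they will still bypass a lower Job.

**Lemma 15.** *For $1\le i\le L$ and all $t$, we have $|D_i(t)|\le8^i$.*

*Proof.* The set $D_1(t)$ is empty. Assume the claim for $i$, at all times, and consider $u\in D_{i+1}(t)$. Let Job $s$ be current on level $i$ at time $t$. Put $t_0=t$. Let $t_1,t_2,t_3$ be the times just after Jobs $s+1,s+2,s+3$ are installed, for those that exist.

*Case 1: $u$ creates a level-$i$ event after $t$.* The host is numbered at least $s$. Its published cut did not cover $u$'s level-$(i+1)$ token on line 22. By Lemma 14, the host is numbered at most $s+2$. By sparseness, this case applies to at most $3\cdot8^i$ updates.

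*Case 2: $u$ created a level-$i$ event by time $t$.* That event is its level-$i$ token, and $V_i(t)$ covers it. Since $u$ has only one event per level, its event after $t$ is on a level below $i$. So $u\in D_i(t_0)$.

*Case 3: $u$ creates no level-$i$ event.* Then it leaves level $i$ on line 22 with its token unchanged, having read some Job $s'$. If $s'\le s$, then $V_i(t)$ covers the token, so $u\in D_i(t_0)$. Otherwise, let $r=\min(s'-s,3)$. The view $V_i(t_r)$ covers the token, by the test on line 22 if $s'\le s+3$, and by Lemma 14 if not. Also, $u$ leaves level $i$ after $t_r$, so its lower events occur after $t_r$. Hence $u\in D_i(t_r)$.

Altogether, $|D_{i+1}(t)|\le3\cdot8^i+4\cdot8^i<8^{i+1}$. ∎

**Lemma 16.** *For $1\le i\le L$, at most $2L\cdot8^i$ events occur on levels $1,\dots,i$ during the term of one level-$i$ Job $K$.*

*Proof.* Let the term begin at time $t$, and consider an update that creates such an event. Fewer than $8^i$ updates have an event hosted by $K$.

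Any other such update creates an event below level $i$ during the term, and left level $i$ before doing so. Its level-$i$ token is either hosted by a predecessor of $K$, or covered by the published cut of $K$ or a predecessor. In both cases $V_i(t)$ covers the token, so the update is in $D_i(t)$.

By Lemma 15, at most $2\cdot8^i$ updates are involved. Each has at most $L$ events on these levels. ∎

**Invariant 17.** *For $0\le i\le L$, every installed level-$i$ Job has at most $48L\cdot8^i$ processors and hosts fewer than $8^i$ events.*

*Proof.* We first show that, in any prefix, the bound on processors implies the bound on events. If $k\le48L\cdot8^i$, then $\lfloor\log_2k\rfloor+1\le7+4L\le11L$. A call to Help that returns false makes $108LT'$ attempts. By Lemma 3(b), at least $97LT'$ of them are unproductive. By Lemma 3(c), the Job has at most $96LT'8^i$ unproductive attempts in total. So fewer than $8^i$ calls return false. Each hosted event follows a different such call.

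We now prove the bound on processors by induction over installations. Suppose a level-$i$ Job $J'$ is about to be installed. By the previous paragraph, the execution so far is sparse.

If $i=L$, there are at most $(L+1)N\le48L\cdot8^L$ events in total. So assume $i<L$, and let $K=J'.\mathit{base}$ be Job $s$ of level $i+1$. The cut of $J'$ agrees with $K.\mathit{pubCut}$ above component $i+1$. Hence all new events of $J'$ lie on levels $1,\dots,i+1$.

None of them occurs after $K$'s term. This is because components $1,\dots,i$ were read before $K$ was read from Cur[$i+1$], and Observation 12(a) applies to component $i+1$.

If $s\ge2$, none of them occurs before the term of Job $s-2$. Indeed, $K.\mathit{pubCut}$ is the cut of Job $s-1$, whose creator first read Job $s-2$ from Cur[$i+1$]. By Observation 12(a), that cut covers every event on levels $1,\dots,i+1$ that preceded this read.

Thus, for every $s$, the new events occur within at most three terms of level $i+1$. By Lemma 16, there are at most $6L\cdot8^{i+1}=48L\cdot8^i$ of them. ∎

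### B.3 Linearization Respects Real-Time Order

A *root cut* is a value of Cur[0].*pubCut*. The *least stamp* of an update is the smallest stamp of any of its events in the whole execution.

Linearize an update at the first moment when the root cut covers one of its events. Break ties by least stamp, and omit updates for which there is no such moment. Linearize a query when it reads Cur[0].

**Lemma 18.** *Every completed operation has a linearization point, and every linearization point lies within its operation.*

*Proof.* This is immediate for queries. By Observation 12(b), an update is linearized after one of its events, and hence after its invocation. By Invariant 17, there are no level-0 events. So an update can leave level 0 only on line 22, when a root cut already covers its token. ∎

### B.4 Linearization is Consistent with Responses

**Lemma 19.** *Let $c$ be a root cut and let $e$ be any event of the execution. Then $c$ covers $e$ if and only if the stamp of $e$ is lexicographically at most $c$.*

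*Proof.* Let $e=(j,a)$ have host $K$. By repeated use of Invariant 13, components $j,\dots,L+1$ of $c$ equal $V_j(t)$ for some time $t$.

If $a\le c[j]$, then $e$ has occurred by time $t$. So the level-$j$ Job current at $t$ is $K$ or a successor. By Invariant 13, $c$ is at least $K.\mathit{pubCut}$ in each component above $j$. Thus $c$ is at least the stamp in every component.

If $a>c[j]$, then $e$ occurs after $t$. So the Job current at $t$ is $K$ or a predecessor. The stamp is then at least $c$ in each component above $j$, and strictly larger in component $j$. Thus it is lexicographically larger. ∎

**Invariant 20.** *For every Job $K$ on level $i$, the Image $K.\mathit{pubImage}$ represents $H(K.\mathit{pubCut})$. It was obtained from the initial Image by at most $L+1-i$ batches.*

*Proof.* This holds for the initial Jobs, including the permanent one. Any other published Image is the result of a Job on level $i$ that started from an Image published on level $i+1$. By line 33, that Job's cut covers every event covered by the starting cut.

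Its program enters exactly the new events in the table. It issues one change for each update that is new to the history or whose smallest stamp has decreased. The claim follows by downward induction on $i$, using Lemma 3(a) and Definition 5. ∎

**Lemma 21.** *Each completed operation returns the response it has in the linearization.*

*Proof.* Let $\sigma$ list the updates that have events, in order of least stamp. By Lemma 19, the history of a root cut $c$ consists of the updates whose least stamps are at most $c$, each carrying its least stamp. It is therefore a prefix of $\sigma$.

By Invariant 13, these prefixes grow. Hence, at all times, the history of the root cut is exactly the sequence of updates linearized so far. By Invariant 20, a query runs on a representation of this sequence. On line 27, an update runs on a prefix that contains it, and its response is the same in every such prefix. ∎

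Lemmas 18 and 21, together with the step count in Section 4.4, prove Theorem 6.

## C Proofs for the Applications and the Lower Bound

We use the following published results.

- With $k$ processors, $k$ items can be sorted in $O(\log k)$ steps [14]. A spanning forest of a graph with $k$ edges can be found in polylogarithmic time [33].
- With $k$ processors, $k$ searches, insertions or deletions in a 2-3 tree of size $n$ take $O(\log n+\log k)$ steps [32].
- A bounded-degree forest on $n$ vertices can be maintained deterministically under batches of $k$ links and cuts, with $O(k\log(1+n/k))$ worst-case work and polylogarithmic depth [7]. The structure is a rake-compress tree of height $O(\log n)$. It answers connectivity, path sum, path minimum, and subtree or whole-tree sum queries in $O(\log n)$ steps.

### C.1 Dynamic Problems

*Proof of Theorem 8.* We build a retroactive batch algorithm. Keep every write of the history in a 2-3 tree ordered by (key, stamp). An update that writes several keys contributes one entry for each.

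A batch of $k$ changes causes $O(k)$ insertions and deletions in this tree. For each affected key, find its last entry, and pass the resulting writes to the given batch algorithm. A response is found by searching for the preceding entry with the same key. A batch takes $O(T+\log N)$ steps and a query still takes $T$, so Theorem 6 applies. This also shows that (1) implies (2), since the $L+1$ batches have total size $O(N\log N)$.

For the converse, take the implementation for $N+1$ processes and operations, and keep the processes' local states in PRAM memory. To apply $k$ writes, run $k$ processes in lock step until all have returned.

In each parallel step, sort the accesses by address. At a cell holding $v$, order them as follows.

1. First come the reads, and the CAS instructions that would leave $v$ unchanged.
2. Next come the other CAS instructions. The first of these succeeds and the rest fail.
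3. Last come the writes.

This is a legal interleaving, and all its outcomes can be computed in $O(\log N)$ steps. Writes to distinct keys commute, so linearizability guarantees the intended map. To answer a query, run it alone and then undo its changes to memory. ∎

### C.2 Examples

*Proof of Corollary 9.* (a) Keep the map in a 2-3 tree. A batch modifies $O(k\log N)$ nodes, which have $O(k\log^2N)$ ancestors. Recompute their fields level by level, and apply Theorem 8.

An interval is written as two keys, its endpoints, each tagged with the interval. They carry values $+1$ and $-1$, so stabbing counts are prefix sums. Each node also stores its extreme coordinates, the minimum prefix sum over the gaps between its consecutive keys, and the total length of the gaps attaining that minimum. These fields combine in constant time. At the root, they give the uncovered length and hence the length of the union.

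For convex hulls, each node stores the hull of its points in immutable balanced trees. This hull is computed from the children's hulls in $O(\log N)$ steps by the bridge search, splits and joins of [31], using path copying.

(b) The map sends each vertex to its parent and an edge weight. We first reduce degrees. Give each vertex $v$ a companion $v'$. If $v$ has a parent, then $v$ points to $v'$ along an edge of the given weight. In turn, $v'$ points along an edge of neutral weight to the companion of $v$'s preceding sibling, or to the parent if there is no such sibling.

Degrees are now at most three, and roots, cycles and the required aggregates are preserved. A batch changes $O(k)$ pointers. They can be found using a 2-3 tree ordered by (parent, child).

Each vertex has at most one outgoing pointer, so each component has at most one cycle. Keep a spanning forest $F$ of the pointer graph in the structure of [7]. Each tree of $F$ has a unique *top*, which has no outgoing edge in $F$. The top's index is the sum of the tree's vertex indices minus the sum of the indices of its edges' tails, so it can be found quickly. The component has a cycle exactly when its top has an outgoing pointer. Call such a pointer *spare*.

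A batch is processed as follows.

1. Collect the spare pointers of the components that contain the tail of a changed pointer. Discard those that are being overwritten.
2. Cut the overwritten pointers from $F$.
3. Treat the new and collected pointers as $O(k)$ edges between trees of $F$. Link a spanning forest of these edges.

A surviving spare pointer that was not collected lies in a component where nothing was cut. So $F$ is again a spanning forest. Each stage has polylogarithmic cost, and Theorem 8 applies.

(c) Ignore stamps and moves. Each batch builds a static structure on the items it adds. A query combines the answers from at most $L+1$ structures. This satisfies Definition 5.

(d) We first show that the construction preserves Monte Carlo guarantees. Put all random bits in the initial Image. Pad lines 8, 27 and 37 so that each takes a fixed number of steps.

The contents of the memory Images then have no influence on the timing or outcome of changes to Cur, the Round pointers, the Logs or the *done* Stores. With the schedule and operations fixed, all cuts and stamps are therefore independent of the random bits. Each query runs on the result of a fixed sequence of at most $L+1$ batches.

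It remains to give a batch algorithm. We use sketches to find replacement edges, following [4, 24]. First make the graph have degree at most three, by replacing each vertex with a path that has one additional node per incident edge [17]. This turns $k$ changes into $O(k)$ changes.

The sketch of Ahn, Guha and McGregor [4] stores polylogarithmically many words per vertex, and an edge change affects only its two endpoints. For any fixed vertex set, the sum of its sketches yields an edge leaving the set, or reports that there is none. It fails with probability at most $N^{-\gamma'}$, for any chosen constant $\gamma'$.

Keep an independent sketch for each pair $(b,r)$ with $b\le L+1$ and $r=O(\log N)$. Store the sketches as vertex weights in a spanning forest $F$, maintained using [7]. Weights are changed by recomputing their ancestors in the rake-compress tree.

In batch $b$, update the sketches, cut the deleted forest edges, and mark the endpoints of all changed edges. A tree with no marked vertex is an unchanged component, so no edge leaves it. In round $r$, each of the $O(k)$ trees with a marked vertex draws an outgoing edge from sketch $(b,r)$. We check that these edges exist, and link a spanning forest of them.

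If the draws succeed, the number of trees with outgoing edges at least halves in each round. So $O(\log N)$ rounds restore a spanning forest. The trees at the start of round $(b,r)$ depend only on sketches used earlier, and are thus independent of sketch $(b,r)$. A union bound over all draws and queries completes the proof. ∎

### C.3 The Lower Bound

*Proof of Theorem 10.* Suppose every operation takes at most $S<\sqrt{P-1}/2$ steps. Let $f$ be identically 1. Processes $1,\dots,P-1$ are *slow*, and slow process $i$ performs a single Add($i$). The remaining process is *fast*.

Run rounds $t=1,\dots,S+1$. In round $t$, the fast process runs alone to complete Set($x_t$) and then a Read, which returns some value $z_t$. After that, each unfinished slow process takes one step.

Choose $x_t$ so that no process has called $f(x_t,\cdot)$ so far, and no slow process will do so in its next step. This excludes at most $(P-1)S+2S^2<P^2$ values, so a choice exists. The execution has at most $3P$ operations.

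We have $z_1=0$. All Adds finish by the end of round $S$, so $z_{S+1}=P-1$. Hence $z_{t+1}-z_t\ge(P-1)/S$ for some $t\le S$.

Stop the execution when the Read of round $t+1$ returns. In this prefix, only the fast process has called $f(x_t,\cdot)$ or $f(x_{t+1},\cdot)$, and only in rounds $t$ and $t+1$. So at most $4S$ entries of these two rows have been examined.

Change their other entries to 0. The same prefix is an execution for the modified oracle, so it must be linearizable for that oracle too. Every Add linearized between the last two Reads uses row $x_t$ or $x_{t+1}$, and distinct Adds use distinct columns. Therefore $z_{t+1}-z_t\le4S$. This gives $P-1\le4S^2$, a contradiction. ∎
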